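\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\bD}{\mathbf D}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sur}{\mathrm{Sur}}
\newcommand{\Ker}{\mathrm{Ker}\,}
\newcommand{\Cl}{\mathrm{Cl}}

\begin{document}

\title[Class field towers and wild ramification]
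{Distribution of $p$-class field towers of wildly ramified extensions in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field of characteristic $p$ and $\Gamma$ any finite
$p$-group. We find the limit distribution of the Galois group of the maximal
unramified pro-$p$ extension of $L$, when $L$ runs over $\Gamma$-extensions of $K$
with fixed ramified places and growing ramification breaks. The constant field is
arbitrary and stays fixed. Over $\F_q(t)$ the answer is a presentation with
Haar-random Frobenius elements. The main step is an asymptotic local-global
principle for all local conditions that are invariant under wild automorphisms
of the completions of $K$.
\end{abstract}
\maketitle

\section*{Introduction}

Fix a prime $p$; the case $p=2$ is allowed. Homomorphisms of profinite groups are
continuous and their subgroups are closed.

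Let $K$ be the function field of a smooth projective curve over $\F_q$, where $q$
is a power of $p$. Fix a set $S$ of $r\geqslant 1$ places. Let $X$ be the
complement of $S$ in the curve and $\Pi=\pi_1(X)$. For $v\in S$ fix an embedding
$K_{sep}\subset K_{v,sep}$, and let $G_v$ be the absolute Galois group of $K_v$,
with upper ramification subgroups $G_v^{(u)}$. If $\theta$ is a homomorphism defined
on $\Pi$, its restriction to $G_v$ is denoted by $\theta_v$.

A surjection $\theta$ of $\Pi$ onto a finite group $\Gamma$ defines a
$\Gamma$-extension $L_\theta/K$. Let $\cG_\theta$ be the Galois group over $K$ of the
maximal unramified pro-$p$ extension of $L_\theta$. The kernel of
$\cG_\theta\to\Gamma$ is the $p$-class field tower group of $L_\theta$. The torsion
of its abelianization is the $p$-part $\Cl_\theta$ of the group of divisor classes of
degree $0$.

The non-abelian Cohen--Lenstra problem asks how Galois groups of maximal unramified
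extensions are distributed in families. Conjectures were made by Boston, Bush and
Hajir \cite{BBH} and by Liu, Wood and Zureick-Brown \cite{LWZ}, and were extended in
\cite{SW, Wi}. Over function fields they are supported by computations of moments
for large $q$, cf.\ \cite{BW, LWZ, SW}. These computations use Hurwitz spaces of
tame covers, and the characteristic is excluded from both the conjectures and the
theorems. At a prime dividing $|\Gamma|$, Gerth's conjecture \cite{Ge} on class
groups of cyclic number fields of prime degree is the subject of the work of Smith
\cite{Sm} and of Koymans and Pagano \cite{KP}. At the characteristic, a model for
class groups was proposed in \cite{CEZ}. None of these works determines the
distribution of the whole tower group over a fixed base field.

In this paper we determine it at the prime $p$, for every $p$-group $\Gamma$ and
every $K$. The set $S$ is fixed, and the genus grows because the ramification breaks
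do. Some restriction on $S$ is necessary, since by genus theory the number of
generators of the tower group grows with the number of ramified places.

The proof requires a count of non-abelian extensions with prescribed local
behaviour. Gundlach and Seguin \cite{GS1, GS2} showed that over $\F_q(t)$ such a count
equals a product of local masses, as in Bhargava's heuristic \cite{Bh}, in two
cases: for $p$-groups of class $\leqslant 2$ counted by the last ramification break,
and for $p$-groups when only one place, of degree prime to $p$, ramifies. They also
showed that the equality fails for discriminants, and suggested that an approximate
version should hold in general. We prove such a version for fixed $S$, with no
restriction on the nilpotent class or on the curve.

\subsection{Main steps}\label{S0.1}\ \medskip

a) {\it Automorphisms of local fields.}
The wild automorphisms of $K_v$ permute the extensions of $K_v$ and preserve their
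ramification filtrations. We prove equidistribution already when the completions of
$L_\theta$ run over single orbits. For this reason we never have to count local
extensions.
\medskip

b) {\it Linearization.}
An automorphism close to the identity has a distinguished lift to a given extension,
and to first order this lift is a vector field. It follows that an orbit is stable
under twisting by many cocycles, in each layer of the ramification filtration.
\medskip

c) {\it Duality.}
The obstructions to globalizing local cocycles are logarithmic differential forms.
After a generic automorphism of $K_v$, no non-zero algebraic form is orthogonal to
all the cocycles from b).
\medskip

d) {\it Relations.}
The relevant quotient of $\Pi$ is obtained from the free product of the $G_v$ and a
free group by imposing finitely many relations. By c), the values of these relations
are equidistributed at the abelian level. An induction based on the Cauchy--Schwarz
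inequality extends this to all nilpotent levels.
\medskip

e) {\it Moments.}
Step d) gives the average number of surjections from $\cG_\theta$ to any finite
group over $\Gamma$, and these averages determine the distribution.

\subsection{Main results}\label{S0.2}

Write $K_v=k_v((t))$. Let $\cA_v$ be the group of automorphisms of $K_{v,sep}$ which
preserve $K_v$ and act on it by a continuous $k_v$-linear substitution
$t\mapsto t+O(t^2)$. It acts on homomorphisms $\phi$ from $G_v$ to a finite group by
$(h\phi)(g)=\phi(h^{-1}gh)$. This action does not change the groups $\phi(G_v^{(u)})$,
so its orbits are finite.

\begin{definition} Let $\Gamma$ be a finite group.

a) A {\it datum} in $\Gamma$ consists of subgroups
$N_v\triangleleft\Delta_v\subset\Gamma$ and surjections
$\bar\phi_v:G_v\to\Delta_v/N_v$, $v\in S$, such that the normal closure $N$ of all
$N_v$ in $\Gamma$ is a $p$-group. Let $\cB_v$ be the stabilizer of $\bar\phi_v$ in $\cA_v$.

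b) A {\it condition of depth} $u\geqslant 1$ is a collection $\tau=(\tau_v)_{v\in S}$,
where $\tau_v$ is a finite non-empty $\cB_v$-stable set of lifts $\phi:G_v\to\Delta_v$
of $\bar\phi_v$ with $\phi(G_v^{(u)})=N_v$.

c) $\cE(\tau)$ is the finite set of surjections $\theta:\Pi\to\Gamma$ such that each
$\theta_v$ is $\Gamma$-conjugate to a member of $\tau_v$.
\end{definition}

Thus the datum records the part of the ramification which stays bounded. For example,
$\tau_v$ may consist of all lifts with a given ramification filtration, or of all
lifts of depth $u$ with a given discriminant. In all limits below the datum is fixed,
$u\to\infty$, and the convergence is uniform in $\tau$.

A {\it group over} $\Gamma$ is a profinite group $\cG$ with a surjection onto $\Gamma$
whose kernel $\cG^0$ is a finitely generated pro-$p$ group. Let $\cG_{\leqslant c}$ be
the finite quotient of $\cG$ by the $(c+1)$-th term of the lower $p$-central series of
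$\cG^0$. Random groups over $\Gamma$ {\it converge in law} if, for every $c$, the laws
of the isomorphism classes over $\Gamma$ of these quotients converge.

Suppose first that $\Gamma$ is a $p$-group. Let $P$ be the free pro-$p$ product of
$\langle x\rangle\simeq\Z_p$ and of copies $\Gamma_v$ of $\Gamma$, $v\in S$. Map $P$ to
$\Gamma\times\Z_p$ by identifying each $\Gamma_v$ with $\Gamma$ and $\langle x\rangle$
with $\Z_p$, and let $P^1$ be the kernel. For $y=(y_v)\in(P^1)^S$ put
\[
\cG(y)=P\big/\big\langle\!\big\langle\,[\Gamma_v,\ x^{\deg v}y_v]\ :\ v\in S\,
\big\rangle\!\big\rangle .
\]

\begin{Thm}\label{T0.1}
Let $K=\F_q(t)$, let $\Gamma$ be a finite $p$-group and let $\Delta_v=N_v=\Gamma$ for
all $v\in S$. If $\theta$ is uniform in $\cE(\tau)$, then $\cG_\theta$ converges in law
to $\cG(y)$, where the $y_v$ are independent and Haar-distributed in $P^1$.
\end{Thm}

This law is a wild counterpart of the model of Boston and Ellenberg \cite{BE} for
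Galois groups with restricted tame ramification.

\begin{Cor}\label{C0.2}
In Theorem \ref{T0.1} suppose that some $v\in S$ has degree prime to $p$. Let $I$ be
the augmentation ideal of $\Z_p[\Gamma]$ and $Y$ a Haar-random
$(r-1)\times(r-1)$ matrix with entries in $I$. Then for any finite
$\Z_p[\Gamma]$-module $T$,
\[
\mathrm{Prob}(\Cl_\theta\simeq T)\longrightarrow
\mathrm{Prob}(I^{r-1}/I^{r-1}Y\simeq T).
\]
\end{Cor}

Now let $K$, $\Gamma$ and the datum be arbitrary. Let $\tau_v^N$ be the set of
$N$-conjugates of members of $\tau_v$.

\begin{Thm}\label{T0.3}
Let $\bar\theta:\Pi\to\Gamma/N$ be a surjection such that each $\bar\theta_v$ is induced
by $\bar\phi_v$. The number of lifts $\theta:\Pi\to\Gamma$ of $\bar\theta$ with
$\theta_v\in\tau_v^N$ for all $v\in S$ equals
\[
(1+o(1))\ |N|\prod_{v\in S}\frac{|\tau_v^N|}{|N|}.
\]
All these lifts are surjective.
\end{Thm}

Let $\deg:G_v\to\hat\Z$ be the unramified quotient, and let
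$\hat\Delta_v\subset\Delta_v\times\hat\Z$ be the preimage of the image of
$(\bar\phi_v,\deg)$. It contains $N_v=N_v\times 0$, and $G_v$ maps onto
$\hat\Delta_v/N_v$. Given a finite group $H$ over $\Gamma$, consider the tuples
$j=(j_v:\hat\Delta_v\to H)_{v\in S}$ of homomorphisms whose composites with
$H\to\Gamma$ are $\Gamma$-conjugate to the projections $\hat\Delta_v\to\Delta_v$. Let
$N(j)$ be the normal closure of all $j_v(N_v)$ in $H$. Let $\nu(j)$ be the number of
surjections $\Pi\to H/N(j)$ whose restriction to each $G_v$ is induced by $j_v$; it is
finite by Hermite's theorem. Put
\[
\mu(H)=\sum_j\nu(j)\,|N(j)|^{1-r}.
\]
If $\mu(\Gamma)=0$, all the sets $\cE(\tau)$ are clearly empty.

\begin{Thm}\label{T0.4}
Suppose $\mu(\Gamma)\ne0$. Then $\cE(\tau)$ is non-empty for large $u$, and for $\theta$
uniform in $\cE(\tau)$:

{\rm a)} the average number of surjections $\cG_\theta\to H$ over $\Gamma$ tends to
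$\mu(H)/\mu(\Gamma)$;

{\rm b)} $\cG_\theta$ converges in law, and the limit is determined by these averages.
\end{Thm}

The next statement has no assumption on the breaks. It applies, for instance, to the
set of all $\theta$ for which $L_\theta/K$ has discriminant of a given degree.

\begin{Cor}\label{C0.5}
Let $\Gamma$ be a $p$-group, $c\geqslant1$ and $\varepsilon>0$. There is a finite list of
data with the following property. Any set of surjections $\Pi\to\Gamma$ defined by
restrictions on the functions $u\mapsto|\theta(G_v^{(u)})|$ is a disjoint union of sets
$\cE(\tau)$, each attached to a datum from the list, on which the law of
$\cG_{\theta,\leqslant c}$ is within $\varepsilon$ in total variation of the limit law for that datum.
\end{Cor}

\subsection{Concluding remarks}\label{S0.3}

For abelian $\Gamma$, Theorem \ref{T0.1} covers the ordering by conductor. Indeed,
the $\theta:\Pi\to\Gamma$ with conductor dividing $\sum_S n_vv$ form a group. For fixed
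$u$ and $v$, those which map $G_v^{(u)}$ into a given proper subgroup of $\Gamma$ form a
subgroup whose index tends to infinity with $\min n_v$.

The argument uses compactness and gives no rate of convergence. It says nothing about
families in which $S$ varies, or about primes other than $p$. We also do not compute
the relative sizes of the pieces in Corollary \ref{C0.5}.

Section \ref{S1} contains the duality statement and the presentation of $\Pi$.
Section \ref{S2} is local and treats steps a)--c). Step d) is carried out in Section
\ref{S3}, and the results stated above are deduced in Section \ref{S4}.

\section{Preliminaries}\label{S1}

\subsection{Artin--Schreier theory with coefficients}\label{S1.1}

Let $\cK=k((t))$ be one of the $K_v$ and $G=G_v$. Extend $\partial=d/dt$ to
$\cK_{sep}$, let $\sigma$ be the $p$-th power map and put $\wp=\sigma-1$. For a finite
separable extension $E/\cK$ denote by $v_E$, $k_E$, $G_E$ its normalized valuation,
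residue field and absolute Galois group.

For a finite $\F_p[G]$-module $Z$ put $\bD(Z)=(Z\otimes\cK_{sep})^G$. The operators
$\sigma$ and $\partial$ act through the second factor, and
\[
H^1(G,Z)=\bD(Z)/\wp\bD(Z).
\]
If $G_E$ acts trivially on $Z$, then $\bD(Z)\subset Z\otimes E$, and we define $v_E(f)$ as
the least valuation of a coordinate of $f$. Elements of $\bD(Z)$ of positive valuation
lie in $\wp\bD(Z)$. Hence only finitely many classes have a representative of valuation
above a given bound, and $H^1(G,Z)$ is countable.

Equivariant additive maps $\omega:Z\to\cK_{sep}\,dt$ are the same as $\cK$-linear maps
$\bD(Z)\to\cK\,dt$. Put
\[
\langle f,\omega\rangle=\mathrm{Tr}_{k/\F_p}\,\mathrm{res}\ \omega(f).
\]
If $\mathcal C$ is the Cartier operator, then
$\langle\sigma f,\omega\rangle=\langle f,\mathcal C\omega\rangle$. So $\omega$ defines a
functional on $H^1(G,Z)$ if and only if $\mathcal C\omega=\omega$. In this case we call
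$\omega$ a {\it form} on $Z$. A form is {\it algebraic} if its values come from
differentials of $K_{sep}$. There are only countably many algebraic forms on $Z$.

\subsection{Ample subgroups}\label{S1.2}

\begin{definition}
A subgroup $V\subset H^1(G,Z)$ is {\it large} if its image in $H^1(G,Z')$ is infinite
for every non-zero quotient module $Z'$ of $Z$. It is {\it ample} if, in addition, no
non-zero algebraic form on $Z$ is orthogonal to $V$.
\end{definition}

The following lemma rests on the fact that a global differential which vanishes in one
completion is zero. The same fact underlies the analogue of Leopoldt's conjecture
for function fields, cf.\ \cite{Ki}.

\begin{Lem}\label{L1.1}
Let $M$ be a finite $\F_p[\Pi]$-module, let $j:Z\to M$ be a $G_v$-morphism whose image
generates $M$ over $\Pi$, and let $V\subset H^1(G_v,Z)$ be ample. Then
$\bigoplus_{w\in S}H^1(G_w,M)$ is the sum of $j(V)$ and the image of $H^1(\Pi,M)$.
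\end{Lem}

\begin{proof}
Let $X'\to X$ be a connected Galois \'etale cover trivializing $M$, and let $\cM$ be the
projective $O(X)$-module of Galois invariants in $M\otimes O(X')$. As $X$ is affine,
$H^1(\Pi,M)=\cM/\wp\cM$.

Consider a functional on $\bigoplus_w H^1(G_w,M)$ which kills $H^1(\Pi,M)$. It is a
continuous functional on $\bigoplus_w\cM\otimes_{O(X)}K_w$ which kills $\cM$. By Serre
duality it is the sum of the residue pairings with some
$\omega\in\Hom(\cM,\Omega(X))$, that is, with a $\Pi$-equivariant map
$\omega:M\to\Omega(X')$. By Subsection \ref{S1.1}, $\mathcal C\omega=\omega$. If the
functional also kills $j(V)$, then the algebraic form $\omega\circ j$ is orthogonal to
$V$, hence zero. The kernel of $\omega$ is a $\Pi$-submodule, so $\omega=0$.
\end{proof}

\subsection{The relations $\rho_i$}\label{S1.3}

Let $Q$ be a finite quotient of $\Pi$ and $X'\to X$ the corresponding cover. Let
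$\Pi_Q$ be the quotient of $\Pi$ obtained by replacing $\Ker(\Pi\to Q)$ by its maximal
pro-$p$ quotient. It is generated by the images of the $G_v$ and finitely many
elements $x_1,\dots,x_a$. Indeed, it suffices to take lifts of generators of $Q$ and of
the finite group $\mathrm{Pic}(X')/p$.

Form the free profinite product of the $G_v$ and the free group on $x_1,\dots,x_a$, and
replace the kernel of its map to $Q$ by the maximal pro-$p$ quotient. We obtain a group
$\cF$ and a surjection $\cF\to\Pi_Q$, whose kernel $R$ is pro-$p$. Suppose $N$ is a normal
$p$-subgroup of a finite group $H$ and $\bar\theta:\Pi_Q\to H/N$ is a homomorphism. Then
to lift $\bar\theta$ to $\cF\to H$ is the same as to lift it separately on each $G_v$ and
each $x_i$. In particular, for a finite $\F_p[\Pi_Q]$-module $M$,
\[
Z^1(\cF,M)=M^a\oplus\bigoplus_{v\in S}Z^1(G_v,M),\qquad Z^1(\Pi_Q,M)=Z^1(\Pi,M).
\]

\begin{Lem}\label{L1.2}
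Let $s=a+r-1$. There are $\rho_1,\dots,\rho_s$ generating $R$ as a normal subgroup of $\cF$
such that, for every $M$ as above, evaluation at the $\rho_i$ gives an exact sequence
\[
0\to Z^1(\Pi_Q,M)\to Z^1(\cF,M)\to M^s\to0 .
\]
\end{Lem}

\begin{proof}
The cover of $X$ with group $\Pi_Q$ has trivial $H^1$ with coefficients in $\F_p$. Hence
$H^2(\Pi_Q,M)$ embeds in $H^2(X,M)$, which is zero because $X$ is affine. So the
cokernel of $Z^1(\Pi_Q,M)\to Z^1(\cF,M)$ is $\Hom_\cF(R,M)$.

To find its dimension use the exact sequence, with coefficients in $M$,
\begin{multline*}
0\to H^0(X)\to\bigoplus_v H^0(G_v)\to H^1_c(X)\to H^1(X)\\
\to\bigoplus_v H^1(G_v)\to H^2_c(X)\to0 .
\end{multline*}
The groups $H^i_c(X_{\bar\F_q},M)$ are finite and vanish for $i\ne1$. So $H^1_c(X)$ and
$H^2_c(X)$ are the kernel and cokernel of an endomorphism of a finite group, and have
the same order. The coboundaries of any group with values in $M$ form a space of
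dimension $\dim M-\dim H^0$. Adding up, we get
\[
\dim\Hom_\cF(R,M)=(a+r-1)\dim M .
\]
The simple modules $M$ are the simple $\F_p[Q]$-modules. So the largest semisimple
quotient of $R/R^p[R,R]$ is isomorphic to that of $\F_p[Q]^s$. Lifts $\rho_i$ of its $s$
generators generate $R$ as a normal subgroup. Then $\Hom_\cF(R,M)\to M^s$ is injective
for every $M$, and it is bijective by the dimension count.
\end{proof}

\section{The groups $\cB(w)$ and their orbits}\label{S2}

In this section $\cK$ and $G$ are as in Subsection \ref{S1.1}.

\subsection{The lifts $h_\delta$}\label{S2.1}

Let $F=k_F((\pi))$ be a finite Galois extension of $\cK$, and let $i_F$ be its largest
lower ramification break ($i_F=0$ if $F/\cK$ is tame). A continuous automorphism $h$ of $F$
has {\it depth} $\geqslant j$, where $j\geqslant1$, if it is $k_F$-linear and
$v_F(h\pi/\pi-1)\geqslant j$. Then $v_F(hb/b-1)\geqslant j$ for all $b\in F^*$.

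The lifts in the next lemma go back to Deligne \cite{De}. They are arithmetical lifts in
the sense of Abrashkin \cite[Subsection 4.2]{Ab}, and the technique of replacing a lift by
its first-order term in Artin--Schreier theory is from \cite[Section 3]{Ab}. We prove
the version that we need.

\begin{Lem}\label{L2.1}
{\rm a)} An automorphism of $F$ of depth $>i_F$ which preserves $\cK$ commutes with
$\Gal(F/\cK)$.

{\rm b)} Let $\delta\in\cK$ and suppose $j:=v_F(\delta\,\partial\pi/\pi)>i_F$. There is an
automorphism $h_\delta$ of $F$ of depth $\geqslant j$ such that $h_\delta(t)=t+\delta$ and,
for all $b\in F$,
\begin{equation}\label{E2.1}
v_F(h_\delta b-b-\delta\,\partial b)\geqslant v_F(b)+2j-i_F .
\end{equation}
\end{Lem}

\begin{proof}
a) The commutator with an element of $\Gal(F/\cK)$ lies in $\Gal(F/\cK)$ and has depth $>i_F$.

b) Write $t=g(\pi)$ with $g\in k_F[[T]]$. The zeros of $g(T)-t$ in the open unit disc are
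the $\gamma\pi$, with $\gamma$ in the inertia group. Put $y_\gamma=\gamma\pi/\pi-1$. By
Weierstrass preparation,
\[
g(\pi(1+Y))-t=\pi g'(\pi)\,Y\,U(Y)\prod_{\gamma\ne1}(1-Y/y_\gamma),
\]
where $U\in1+YO_F[[Y]]$ and $v_F(y_\gamma)\leqslant i_F$. So the equation
$g(\pi(1+\epsilon))=t+\delta$ reads
\[
\epsilon\Big(1+\sum_{i\geqslant1}c_i\epsilon^i\Big)=\delta\,\partial\pi/\pi,
\qquad v_F(c_i)\geqslant-i\cdot i_F .
\]
Iteration gives a solution with $v_F(\epsilon-\delta\,\partial\pi/\pi)\geqslant2j-i_F$. Put
$h_\delta(\pi)=\pi(1+\epsilon)$. Then \eqref{E2.1} follows from Taylor's formula.
\end{proof}

Fix a surjection $\bar\phi$ from $G$ to a finite group, and let $E=k_E((\varpi))$ be the
fixed field of its kernel. For $w\geqslant w_0:=i_E+1$, let $\cB(w)$ be the group of
automorphisms of $\cK_{sep}$ which preserve $\cK$ and $E$ and have depth $\geqslant w$ on $E$.
It contains $G_E$, is normal in $\cB(w_0)$, and fixes $\bar\phi$ by Lemma \ref{L2.1}a). The group
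\[
\cH=\cB(w_0)/G_E
\]
is a compact group of automorphisms of $E$. It is infinite by Lemma \ref{L2.1}b), so its
Haar measure has no atoms.

Let $Z$ be a finite $\F_p[\Gal(E/\cK)]$-module. The group $\cB(w_0)$ acts on cocycles by
$(h\psi)(g)=\psi(h^{-1}gh)$. The induced action on $H^1(G,Z)$ comes from the action of
$\cH$ on the second factor of $Z\otimes E$. In particular, any given class is fixed by
$\cB(w)$ for large $w$.

\subsection{Generic translates}\label{S2.2}

\begin{Prop}\label{P2.2}
If $V\subset H^1(G,Z)$ is large, then $hV$ is ample for almost all $h\in\cH$.
\end{Prop}

\begin{proof}
Clearly $hV$ is large. Since the algebraic forms are countable, it suffices to show that a
given form $\omega\ne0$ is orthogonal to $hV$ with probability $0$. Replacing $Z$ by
$Z/\Ker\omega$, we may assume that $\omega$ is injective and $V$ is infinite. Fix a
non-trivial character $\mathbf e$ of $\F_p$, and for $\alpha\in H^1(G,Z)$ put
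\[
J(\alpha)=\int_\cH\mathbf e(\langle h\alpha,\omega\rangle)\,dh .
\]
For a finite subgroup $W\subset V$, the probability that $hW$ is orthogonal to $\omega$ is
the average of $J$ over $W$. So it is enough to prove that $J(\alpha)\to0$ as $\alpha$ leaves
every finite set.

Choose a representative $f$ of $\alpha\ne0$ with the largest valuation $v_E(f)=-n$. Then
$n\to\infty$. We claim that
\begin{equation}\label{E2.2}
v_E(\partial f)\leqslant-n+O(1).
\end{equation}
Indeed, $\partial$ is an endomorphism of the finite-dimensional $\cK^p$-space $\bD(Z)$ with
kernel $\sigma\bD(Z)$. Hence there is $f_1\in\bD(Z)$ with
$v_E(f-\sigma f_1)\geqslant v_E(\partial f)-O(1)$. If the left side exceeded $-n$, then
$v_E(f_1)=-n/p$, and $f-\sigma f_1+f_1$ would be a better representative.

Let $\mathfrak a=\{\delta\in\cK:v_E(\delta)\geqslant2n/3\}$. For large $n$ and
$\delta\in\mathfrak a$, Lemma \ref{L2.1} gives $h_\delta\in\cH$, and by \eqref{E2.1}
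\[
\langle h_\delta h\alpha,\omega\rangle=\langle h\alpha,\omega\rangle+
\langle\delta\,\partial(hf),\omega\rangle .
\]
Replace $h$ by $h_\delta h$ in the integral and average over $\delta\in\mathfrak a$. We find
that $|J(\alpha)|$ is at most the probability that
\begin{equation}\label{E2.3}
v_E\big(\omega(\partial(hf))/dt\big)\geqslant-2n/3-O(1).
\end{equation}

Choose a basis $z_1,\dots,z_d$ of $Z$ and write $\omega(z_i)=g_i(\varpi)\,dt$ with
$g_i\in k_E((T))$. The differentials $\omega(z_i)$ are fixed by $\mathcal C$ and independent
over $\F_p$. Applying $\mathcal C$ to a shortest relation shows that the $g_i$ are
independent over $k_E$. Multiply $\partial f$ by a power of $\varpi$ to get a vector
$b=(b_i)\in E^d$ of valuation $0$. We have $\partial(hf)=h(\partial f)\,\partial(ht)$, and
$\partial(ht)$ is a unit. Applying $h^{-1}$ to \eqref{E2.3} and using \eqref{E2.2}, we obtain
\[
v_E\Big(\sum_i b_i\,g_i(h^{-1}\varpi)\Big)\geqslant n/3-O(1).
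\]
Let $P_m(b)$ be the probability that the left side is $\geqslant m$. The series
$\sum b_ig_i(T)$ is non-zero and has integral coefficients, so it has finitely many zeros in
the punctured open unit disc. As $h^{-1}\varpi$ determines $h$, the numbers $P_m(b)$
decrease to $0$ when $m\to\infty$. Each $P_m$ is locally constant on the compact set of
vectors of valuation $0$. By Dini's theorem the convergence is uniform in $b$, and so
$J(\alpha)\to0$.
\end{proof}

\subsection{Diffuse sequences}\label{S2.3}

Let $N$ be a normal $p$-subgroup of a finite group $\Delta$, and let
$\bar\phi:G\to\Delta/N$ be surjective. Consider a chain
\begin{equation}\label{E2.4}
N=N_0\supset N_1\supset\dots\supset N_m=1
\end{equation}
of normal subgroups of $\Delta$ whose {\it layers} $Z_l=N_l/N_{l+1}$ are elementary abelian
and centralized by $N$. The layers are $G$-modules through $\bar\phi$. If
$\phi:G\to\Delta/N_{l+1}$ lifts $\bar\phi$ and $\psi\in Z^1(G,Z_l)$, then the pointwise product
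$\psi\phi$ is again such a lift.

\begin{definition}
A sequence of random lifts $\phi_n:G\to\Delta$ of $\bar\phi$ is {\it diffuse} if there are a
chain \eqref{E2.4} and ample subgroups $V_l\subset H^1(G,Z_l)$ with the following property.
For each $l$ and each cocycle $\psi$ with class in $V_l$, the law of $\phi_n\bmod N_{l+1}$ is
invariant under multiplication by $\psi$ for all large $n$.
\end{definition}

\begin{Prop}\label{P2.3}
Let $\phi_n:G\to\Delta$ be lifts of $\bar\phi$ such that $\phi_n(G^{(u_n)})=N$ and
$u_n\to\infty$. Put $w_n=[\sqrt{u_n}]$ and $O_n=\cB(w_n)\phi_n$. There is a subsequence
along which, for almost all $h\in\cH$, the uniform random elements of the sets $hO_n$ form a
diffuse sequence.
\end{Prop}

\begin{proof}
We pass to subsequences freely, and $O(1)$ means bounded independently of $n$. It suffices
to find a chain \eqref{E2.4} and {\it large} subgroups $V_l$ such that each cocycle with
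class in $V_l$ preserves $O_n\bmod N_{l+1}$ for large $n$. Indeed, the same then holds for
$hV_l$ and $hO_n$. The uniform measure on an orbit projects to the uniform measure on its
image, and Proposition \ref{P2.2} applies.
\medskip

a) {\it The chain.}
Let $L_n$ be the fixed field of $\Ker\phi_n$. For $\gamma\in N\setminus1$ let
$i_n(\gamma)\geqslant u_n$ be the lower ramification number of $\gamma$ on $L_n$. We may assume
that each difference $i_n(\gamma)-i_n(\gamma')$ is constant or tends to $\pm\infty$. This gives
a chain \eqref{E2.4} of ramification subgroups and numbers $\beta_{n,l}$ such that
\[
i_n(\gamma)=\beta_{n,l}+O(1)\ \text{ on }N_l\setminus N_{l+1},\qquad
\beta_{n,l+1}-\beta_{n,l}\to\infty .
\]
We have $i_n([\gamma,\gamma'])\geqslant i_n(\gamma)+i_n(\gamma')$ and
$i_n(\gamma^p)\geqslant p\,i_n(\gamma)$. So the layers are elementary abelian and centralized
by $N$.

Fix $l$ and put $Z=Z_l$, $\beta=\beta_{n,l}$. Dividing by a ramification subgroup does not
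change the remaining lower ramification numbers \cite[Ch.~IV, \S1]{Se}, so we may assume
$N_{l+1}=1$. Let $F=L_n^Z=k_E((\pi))$; this field depends on $n$. Then
$\beta-i_F\to\infty$. The extension $F/E$ has constant $p$-power degree $e$, and its breaks
are $\geqslant u_n$.
\medskip

b) {\it The subgroup $V$.}
Let $V(n)$ be the set of classes in $H^1(G,Z)$ which are fixed by $\cB(w_n)$ and all of whose
cocycles preserve $O_n$. Coboundaries preserve $O_n$, because $G_F\subset\cB(w_n)$ acts on it
through conjugation by all elements of $Z$. So $V(n)$ is a subgroup. Since
$h(\psi\phi)=(h\psi)(h\phi)$, a class fixed by $\cB(w_n)$ lies in $V(n)$ as soon as one of its
cocycles takes one element of $O_n$ into $O_n$.

As $H^1(G,Z)$ is countable, we may assume that every class lies in $V(n)$ either for all
large $n$ or for no large $n$. Let $V$ be the group of classes of the first kind. It remains
to prove that $V$ is large.
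\medskip

c) {\it Linearization.}
The restriction $\phi_n:G_F\to Z$ is the Artin--Schreier character of some $f\in Z\otimes F$.
Choose $f$ to be a constant plus a combination of negative powers of $\pi$ with exponents
prime to $p$. For each non-zero $\lambda:Z\to\F_p$, the element $\lambda f$ then has a pole of
order $\beta+O(1)$, prime to $p$.

Choose $\delta_n\in\cK$ with $v_F(\delta_n\partial\pi/\pi)=\beta+O(1)$, and put
$f'_n=\delta_n\partial f$. Then $v_F(\lambda f'_n)=O(1)$ for all $\lambda\ne0$. Fix a basis of $Z$,
and let $b_n\in Z\otimes E$ be the coordinatewise norm of $f'_n$. The breaks of $F/E$ tend to
infinity, so $b_n$ differs from the coordinatewise $e$-th power of $f'_n$ by an element whose
valuation tends to infinity. Hence $v_E(\lambda b_n)=O(1)$. We may assume that
$b_n\to b\in Z\otimes E$, and then $\lambda b\ne0$ for all $\lambda\ne0$.

Fix $\xi\in\cK^*$, and let $\chi_\xi:G_E\to Z$ be the Artin--Schreier character of $\xi^eb$. It
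does not depend on $n$. For large $n$, Lemma \ref{L2.1} gives an automorphism
$h=h_{\xi\delta_n}$ of $F$ of depth $\geqslant\beta-O(1)$. It commutes with $\Gal(F/\cK)$, so it
preserves $E$, and any extension of $h$ to $\cK_{sep}$ lies in $\cB(w_n)$. For the same reason
$h\phi_n\equiv\phi_n\bmod Z$, that is,
\[
h\phi_n=\psi_\xi\phi_n,\qquad\psi_\xi\in Z^1(G,Z).
\]
On $G_F$ the cocycle $\psi_\xi$ is the character of $hf-f$. By \eqref{E2.1},
\[
v_F(hf-f-\xi f'_n)\geqslant\beta-i_F-O(1)\to\infty .
\]
An element and its coordinatewise $e$-th power define the same character. So for large $n$
the maps $\psi_\xi$ and $\chi_\xi$ agree on $G_F$, and
\begin{equation}\label{E2.5}
\psi_\xi|_{G_E}-\chi_\xi\in\Hom(\Gal(F/E),Z).
\end{equation}
The order $C$ of the last group does not depend on $n$.
\medskip

d) {\it $V$ is large.}
Let $Z'$ be a non-zero quotient of $Z$, and take $\lambda\ne0$ factoring through $Z'$. By Lemma
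\ref{L2.4} below, there are arbitrarily big finite sets $\Xi\subset\cK^*$ on which the characters
$\lambda\chi_\xi$ are distinct. Fix such a set and take $n$ large. The element \eqref{E2.5} is
constant on a subset of $\Xi$ of size at least $|\Xi|/C$. For $\xi,\xi'$ in this subset,
$\psi_\xi-\psi_{\xi'}$ restricts to $\chi_\xi-\chi_{\xi'}$ on $G_E$. Restriction to $G_E$ has finite
kernel, so the class of $\psi_\xi-\psi_{\xi'}$ lies in a finite set independent of $n$. Hence it
is fixed by $\cB(w_n)$. This cocycle takes $\psi_{\xi'}\phi_n\in O_n$ to $\psi_\xi\phi_n\in O_n$.
So its class lies in $V(n)$, and therefore in $V$. Thus the image of $V$ in $H^1(G,Z')$ has at
least $|\Xi|/C$ elements.
\end{proof}

\begin{Lem}\label{L2.4}
If $b\in E^*$ and $e\geqslant1$ is a power of $p$, then the group $\{\xi^eb:\xi\in\cK\}$ has
infinite image in $E/\wp E$.
\end{Lem}

\begin{proof}
If $e>1$ and $b=b_1^p$, replace $(e,b)$ by $(e/p,b_1)$; the image does not change. If we arrive
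at $e=1$, pass to the subgroup $\cK^pb$ or $\cK^ptb$. So we may assume that $e>1$ and
$\partial b\ne0$. Then $z=\xi^eb$ satisfies $v_E(\partial z)=v_E(z)+O(1)$. If $z=\wp(y)$ and
$v_E(z)<0$, then $\partial z=-\partial y$, whence $v_E(\partial z)\geqslant v_E(z)/p-O(1)$. So our
group is unbounded, while its intersection with $\wp E$ is bounded.
\end{proof}

\section{Equidistribution of the relations}\label{S3}

\subsection{Statement}\label{S3.1}

Fix $Q$, $\cF$, $x_i$ and $\rho_i$ as in Subsection \ref{S1.3}. A {\it system} consists of:
\medskip

--- independent diffuse sequences $\phi_{v,n}:G_v\to\Delta_v$, $v\in S$, lifting surjections
$\bar\phi_v:G_v\to\Delta_v/N_v$, together with their chains and ample subgroups;
\medskip

--- a finite group $H$ and homomorphisms $j_v:\Delta_v\to H$ such that the normal closure $N$
of all $j_v(N_v)$ is a $p$-group;
\medskip

--- a surjection $\bar\theta:\Pi_Q\to H/N$ such that each $\bar\theta_v$ is induced by $j_v$ and
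$\bar\phi_v$.
\medskip

Choose lifts $\tilde x_i\in H$ of the $\bar\theta(x_i)$. Given lifts $\phi=(\phi_v)$ of the
$\bar\phi_v$ and $g=(g_v,g_i)\in N^{r+a}$, define $\Theta(\phi,g):\cF\to H$ by
\[
\Theta|_{G_v}=g_v\,(j_v\phi_v)\,g_v^{-1},\qquad\Theta(x_i)=g_i\tilde x_i .
\]
It lifts $\bar\theta$, so $\rho(\phi,g):=(\Theta(\rho_1),\dots,\Theta(\rho_s))$ lies in $N^s$.

\begin{Thm}\label{T3.1}
Let $\phi_n=(\phi_{v,n})_{v\in S}$, and let $g$ be uniform in $N^{r+a}$ and independent of
$\phi_n$. Then the law of $\rho(\phi_n,g)$ tends to the uniform law on $N^s$.
\end{Thm}

The proof occupies the rest of this section. The passage to a fibre square in Subsection
\ref{S3.3} is adapted from the theory of polynomial orbits on nilmanifolds \cite{Le, GT}.

We use induction on the total number of layers. If there are none, then $N=1$. Otherwise
fix a place $v$ whose chain has a layer. Let $Z_v\subset N_v$ be its last layer and $V$ the
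corresponding ample subgroup. Let $Z$ be the normal closure of $j_v(Z_v)$ in $H$. Passing
to $H/Z$ and $\Delta_v/Z_v$ gives a system with fewer layers. So
\begin{equation}\label{E3.1}
\text{the theorem holds modulo }Z^s .
\end{equation}

Choose normal subgroups $N=U_1\supset U_2\supset\cdots$ of $H$ and $c\geqslant1$ such that
\begin{equation}\label{E3.2}
[U_i,U_{i'}]\subset U_{i+i'},\qquad Z\subset U_2,\qquad Z\cap U_{c+1}=1 .
\end{equation}
For example, $U_i$ may be the $\lceil i/2\rceil$-th term of the lower central series of $N$.
We use a second induction on $c$, over all systems with the given number of layers. If $c=1$,
then $Z=1$ and we are done by \eqref{E3.1}. Suppose $c\geqslant2$.

Put $B=[Z,N]$ and $M=Z/B$. Then $M$ is an $\F_p[\Pi_Q]$-module, generated by $j_v(Z_v)$ because
$\bar\theta$ is surjective.

\subsection{The abelian step}\label{S3.2}

\begin{Lem}\label{L3.2}
The theorem holds modulo $B^s$.
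\end{Lem}

\begin{proof}
Work in $H/B$, where $N/B$ centralizes $M$. Suppose $\kappa\in Z^1(\cF,M)$ is a coboundary on
each $G_w$, $w\ne v$, and has class in $j_v(V)$ on $G_v$. Multiplication of $\Theta(\phi_n,g)$ by
$\kappa$ is achieved by multiplying $\phi_{v,n}$ by a fixed cocycle with class in $V$, and $g$
by a fixed element of $M^{r+a}$. So it preserves the law of $\Theta(\phi_n,g)$ for large $n$. It
translates $\rho(\phi_n,g)$ by $(\kappa(\rho_i))_i\in M^s$.

Every element of $M^s$ arises in this way. Indeed, by Lemma \ref{L1.2} it comes from some
cocycle on $\cF$. By Lemma \ref{L1.1} we can subtract a cocycle on $\Pi_Q$ so as to obtain the
required local classes. Thus the law of $\rho(\phi_n,g)$ is invariant under $M^s$ for large $n$,
and we conclude by \eqref{E3.1}.
\end{proof}

Put $A=Z\cap U_c$. By \eqref{E3.2} it is central in $N$. In view of Lemma \ref{L3.2}, it
remains to show that
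\begin{equation}\label{E3.3}
\EE\,\Phi(\rho(\phi_n,g))\to0
\end{equation}
for every $\Phi:N^s\to\mathbb C$ with zero average on each coset of $B^s$. These functions form an
$A^s$-stable space. So we may assume that $A^s$ acts on $\Phi$ by a character, and that
$|\Phi|\leqslant1$.

\subsection{The fibre square}\label{S3.3}

For $\psi\in Z^1(G_v,Z_v)$, let $\kappa_\psi\in Z^1(\cF,M)$ be equal to $j_v\psi$ on $G_v$ and to
zero on the other $G_w$ and on the $x_i$. Let $\tilde V$ be the group of $\psi$ with class in $V$
such that $\kappa_\psi(\rho_i)=0$ for all $i$. It has finite index among the cocycles with class
in $V$. Call $\psi\in\tilde V$ {\it good} if $\psi(\Ker\bar\phi_v)=Z_v$. Write $\psi\phi_n$ for the
tuple obtained by multiplying the $v$-component of $\phi_n$ by $\psi$.

\begin{Lem}\label{L3.3}
If $\psi$ is good and $b$ is uniform in $B^{r+a}$, independent of $\phi_n$ and $g$, then
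\[
\EE\ \Phi(\rho(\psi\phi_n,bg))\,\overline{\Phi(\rho(\phi_n,g))}\to0 .
\]
\end{Lem}

\begin{proof}
We construct a new system. Put
\begin{align*}
\Delta_v^\square&=\{(y,y')\in\Delta_v\times\Delta_v:\ y\in Z_vy'\},\\
H^\square&=\{(y,y')\in H\times H:\ y\in Zy'\}.
\end{align*}
Embed the chain of $\Delta_v$ diagonally in $\Delta_v^\square\simeq Z_v\rtimes\Delta_v$. Since
$N_v$ centralizes $Z_v$, its terms remain normal and its layers are the same $G_v$-modules. The
pairs $(\psi\phi_{v,n},\phi_{v,n})$ lift the homomorphism
$(\psi,\bar\phi_v):G_v\to Z_v\rtimes(\Delta_v/N_v)$, which is surjective because $\psi$ is good.
They form a diffuse sequence with the same ample subgroups as before. Keep the sequences at
$w\ne v$ unchanged. Map $\Delta_v^\square$ to $H^\square$ by $j_v\times j_v$, and the other
$\Delta_w$ diagonally.

The normal closure of the diagonal copies of all $j_w(N_w)$ contains the diagonal copy of $N$,
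and hence $B\times1$. So it equals
\[
N^\square=\{(y,y')\in N\times N:\ y\in By'\},
\]
which is the kernel of the surjection $H^\square\to M\rtimes(H/N)$ given by
$(zy,y)\mapsto(zB,yN)$. As $\psi\in\tilde V$, the pair $(\kappa_\psi,\bar\theta)$ is a homomorphism
$\Pi_Q\to M\rtimes(H/N)$, and it has the required local restrictions. Its image maps onto $H/N$
and contains $j_v(Z_v)$, so it is surjective.

We have obtained a system with the same number of layers. The pair $(bg,g)$ is uniform in
$(N^\square)^{r+a}$, and the associated homomorphism $\cF\to H^\square$ is
$(\Theta(\psi\phi_n,bg),\Theta(\phi_n,g))$. Put
\[
U_i^\square=\{(y,y')\in N^\square\cap(U_i\times U_i):\ y\in U_{i+1}y'\}.
\]
These subgroups are normal in $H^\square$, and $U_1^\square=N^\square$. Commutators induce
well-defined maps $U_i/U_{i+1}\times U_{i'}/U_{i'+1}\to U_{i+i'}/U_{i+i'+1}$, so
$[U_i^\square,U_{i'}^\square]\subset U_{i+i'}^\square$. The normal closure of the diagonal copy of
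$j_v(Z_v)$ lies in $(Z\times Z)\cap U_2^\square$. Finally, $(Z\times Z)\cap U_c^\square$ is the
diagonal copy $A^\square$ of $A$.

So the system with group $H^\square/A^\square$ satisfies \eqref{E3.2} with $c-1$ in place of $c$,
and the theorem holds for it. The function $\Phi(y)\overline{\Phi(y')}$ on $(N^\square)^s$ is
invariant under $(A^\square)^s$. Its mean is zero, because $\Phi$ has zero average on each coset of
$B^s$. The lemma follows.
\end{proof}

\subsection{The end of the proof of Theorem \ref{T3.1}}\label{S3.4}

For any $\psi$, the group $\psi(\Ker\bar\phi_v)$ is a submodule of $Z_v$. Given a proper submodule
$Z'$, the $\psi\in\tilde V$ with $\psi(\Ker\bar\phi_v)\subset Z'$ form a subgroup with finite image in
$H^1(G_v,Z_v/Z')$. It has infinite index in $\tilde V$, since $V$ is large. So for any
$\varepsilon>0$ there is a finite subgroup $W\subset\tilde V$ in which the proportion of good elements
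exceeds $1-\varepsilon$.

For large $n$, the law of $(\phi_n,g)$ is invariant under $W\times B^{r+a}$. Average over this
group, apply the Cauchy--Schwarz inequality, and use the invariance once more. This gives
\begin{align*}
|\EE\,\Phi(\rho(\phi_n,g))|^2
&\leqslant\EE_{\phi_n,g}\big|\EE_{\psi,b}\,\Phi(\rho(\psi\phi_n,bg))\big|^2\\
&=\EE_{\psi\in W}\ \EE_{\phi_n,g,b}\ \Phi(\rho(\psi\phi_n,bg))\,\overline{\Phi(\rho(\phi_n,g))}.
\end{align*}
By Lemma \ref{L3.3}, the upper limit of the last expression is at most $\varepsilon$. This proves
\eqref{E3.3} and the theorem. \qed

\section{Applications to class field towers}\label{S4}

\subsection{The local-global principle}\label{S4.1}

\begin{Prop}\label{P4.1}
In the situation of Theorem \ref{T0.3}, choose $\phi_v\in\tau_v$ and $g_v\in N$ uniformly and
independently. The average number of lifts $\theta:\Pi\to\Gamma$ of $\bar\theta$ with
$\theta_v=g_v\phi_vg_v^{-1}$ for all $v\in S$ tends to $|N|^{1-r}$.
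\end{Prop}

\begin{proof}
Take $Q=\Gamma/N$ and $H=\Gamma$ in Section \ref{S3}, with the inclusions as $j_v$. A homomorphism
$\Theta(\phi,g)$ factors through $\Pi_Q$ if and only if $\rho(\phi,g)=1$. So the average in question
equals $|N|^a\,\mathrm{Prob}(\rho(\phi,g)=1)$.

Splitting $\tau_v$ into orbits, we may assume that it is one orbit of the group
$\cB(w_0)\subset\cB_v$ attached to $\bar\phi_v$. It suffices to show that any sequence of such
collections with $u\to\infty$ has a subsequence with the stated limit. Apply Proposition
\ref{P2.3} at each $v$. The uniform measure on $\tau_v$ is the Haar average of the uniform measures
on the sets $h_vO_{v,n}$. For almost all $(h_v)$ these measures define a system. For this
system, by Theorem \ref{T3.1}, the probability that $\rho=1$ tends to $|N|^{-s}$. It remains to
apply dominated convergence and to recall that $a-s=1-r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T0.3}]
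Both sides are additive over the orbits of $N\times\cB_v$ in $\tau_v^N$, so we may assume that
$\tau_v$ is one $\cB_v$-orbit. Then $g_v\phi_vg_v^{-1}$ is uniform in $\tau_v^N$, and the formula is
Proposition \ref{P4.1}.

The image of a lift maps onto $\Gamma/N$ and contains an $N$-conjugate of each $N_v$. So its
intersection with $N$ maps to a $\Gamma/N$-submodule of $N/N^p[N,N]$ which contains the images of all
$N_v$. This submodule is the whole module, and hence the image contains $N$.
\end{proof}

\subsection{Moments}\label{S4.2}

\begin{proof}[Proof of Theorem \ref{T0.4}]
The set $\cE(\tau)$ is a disjoint union of similar sets for which each $\tau_v$ is one
$\cB_v$-orbit. So assume that this is the case. For $\phi\in\tau_v$, the homomorphism
$\hat\phi=(\phi,\deg):G_v\to\hat\Delta_v$ is surjective, and its kernel is the intersection of
$\Ker\phi$ with the inertia group.

For a finite group $H$ over $\Gamma$, let $T(H)$ be the set of triples $(\tilde\theta,j,(\phi_v))$,
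where $\tilde\theta:\Pi\to H$ is surjective, $j$ is as in the definition of $\mu(H)$,
$\phi_v\in\tau_v$ and $\tilde\theta_v=j_v\hat\phi_v$. For fixed $j$, the groups
$j_v(N_v)\subset j_v(\hat\Delta_v)$ define a datum in $H$, because $N(j)$ is a $p$-group. The
homomorphisms $j_v\hat\phi_v$ form a condition of depth $u$ for it. Conjugation of the $j_v$ by
elements of $N(j)$ changes neither $N(j)$ nor $\nu(j)$. Apply Proposition \ref{P4.1} to each such
conjugacy class of tuples and to each of the $\nu(j)$ surjections onto $H/N(j)$. All the lifts
counted are surjective, so
\begin{equation}\label{E4.1}
|T(H)|=(\mu(H)+o(1))\prod_{v\in S}|\tau_v| .
\end{equation}

Consider the natural maps $T(H)\to T(\Gamma)\to\cE(\tau)$. The second map is surjective, and its
fibres have constant size. Indeed, for $H=\Gamma$ the group $\Gamma\times\cB_v$ acts transitively on
the pairs $(j_v,\phi_v)$, and the map $(j_v,\phi_v)\mapsto j_v\hat\phi_v$ is equivariant.

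A lift $\tilde\theta$ of $\theta$ factors through $\cG_\theta$ if and only if each $\tilde\theta_v$
kills $\Ker\hat\phi_v$, and then it determines $j$. So the fibre of the first map over a triple
with first entry $\theta$ is the set $\Sur_\Gamma(\cG_\theta,H)$ of surjections over $\Gamma$. The
average of $|\Sur_\Gamma(\cG_\theta,H)|$ is therefore $|T(H)|/|T(\Gamma)|$. Now \eqref{E4.1} gives
non-emptiness and a).

By Hermite's theorem there are finitely many possibilities for $\theta\bmod N$. For each of them
$\cG_\theta$ is a quotient of the corresponding group $\Pi_Q$. It is generated by $x_1,\dots,x_a$
and by quotients of the finitely generated groups $\hat\Delta_v$. So for fixed $c$, the groups
$\cG_{\theta,\leqslant c}$ belong to a finite set of isomorphism classes. When this set is ordered by
size, the matrix $(|\Sur_\Gamma(H',H)|)$ is triangular with non-zero diagonal. Inverting it
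expresses the law of $\cG_{\theta,\leqslant c}$ through the averages in a). This proves b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C0.5}]
To $\theta$ and $u\geqslant1$ attach the datum $\Delta_v=\theta(G_v)$, $N_v=\theta(G_v^{(u)})$,
$\bar\phi_v=\theta_v\bmod N_v$. It has $\mu(\Gamma)\ne0$, and for given $u$ only finitely many data
arise. Put $u_1=1$. Given $u_i$, choose $u_{i+1}>u_i$ so that, for all data arising from $u_i$,
the error in Theorem \ref{T0.4}b) at depth $u_{i+1}$ is less than $\varepsilon$.

For each $\theta$ there is a least $i\leqslant r\log_p|\Gamma|+1$ such that
$\theta(G_v^{(u_i)})=\theta(G_v^{(u_{i+1})})$ for all $v$. Take the datum attached to $\theta$ and
$u_i$, and put $\tau_v=\cB_v\theta_v$. This is a condition of depth $u_{i+1}$. The resulting sets
$\cE(\tau)$ are equal or disjoint, and the functions $u\mapsto|\theta(G_v^{(u)})|$ are the same for
all members of one set.
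\end{proof}

\subsection{The rational function field}\label{S4.3}

\begin{proof}[Proof of Theorem \ref{T0.1}]
Here $\hat\Delta_v=\Gamma\times\hat\Z$. Up to conjugation, $j_v$ is given by a homomorphic section
$\iota_v:\Gamma\to H$ and an element $z_v\in H^0$ which centralizes $\iota_v(\Gamma)$. Let $N_\iota$
be the normal closure of the $\iota_v(\Gamma)$ and put $N_\iota^0=N_\iota\cap H^0$.

All unramified extensions of $\F_q(t)$ are constant. So $\nu(j)$ is the number of generators
$\bar x$ of $H/N_\iota$ with $\bar x^{\deg v}=z_vN_\iota$ for all $v$; it is zero unless this
quotient is cyclic. The conjugations contribute the same factor $|\mathrm{Inn}\,\Gamma|^r$ to
$\mu(H)$ and to $\mu(\Gamma)$. Hence $\mu(\Gamma)\ne0$ and
\begin{equation}\label{E4.2}
\frac{\mu(H)}{\mu(\Gamma)}=\sum_{(\iota_v),\ \bar x,\ (z_v)}|N_\iota^0|^{1-r},
\end{equation}
where the sum is over all tuples with the above properties.

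On the other hand, a surjection $P\to H$ over $\Gamma$ is given by sections $\iota_v$ and an
element of $H^0$ which generates $H/N_\iota$. Each generator $\bar x$ has $|N_\iota^0|$ lifts to
$H^0$. The group $P^1$ is the kernel of the map from the normal closure of the $\Gamma_v$ to
$\Gamma$, so its image in $H$ is $N_\iota^0$. Therefore the images $z_v$ of the elements
$x^{\deg v}y_v$ are independent, and each is uniform among the $|N_\iota^0|$ elements of $H^0$ above
$\bar x^{\deg v}$. The surjection factors through $\cG(y)$ exactly when each $z_v$ centralizes
$\iota_v(\Gamma)$. So the average of $|\Sur_\Gamma(\cG(y),H)|$ is also given by \eqref{E4.2}. The
triangularity argument of Subsection \ref{S4.2} identifies the two laws.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C0.2}]
Put $\Lambda=\Z_p[\Gamma]$, and let $I_P$ be the augmentation ideal of $\Z_p[[P]]$. The
abelianization of $P^0=\Ker(P\to\Gamma)$ is the kernel of the map
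\[
\Lambda\,\hat\otimes_{\Z_p[[P]]}I_P=\Lambda\oplus I^r\longrightarrow I,
\]
which is zero on $\Lambda$ and is the sum on $I^r$. So it is isomorphic to $\Lambda\oplus I^{r-1}$.
The map to $\Z_p$ is the augmentation of the first coordinate, and $P^1$ maps onto its kernel
$I^r$.

Let $\tilde Y$ be the $r\times r$ matrix whose rows are the images of the elements
$x^{\deg v}y_v$. It is obtained from a Haar-random matrix over $I$ by adding $(\deg v)_{v\in S}$ to
the first column. The relations of $\cG(y)$ become the multiples of these rows by elements of
$I$. So the abelianization of $\cG(y)^0$ is an extension of $\Z_p$ by $I^r/I^r\tilde Y$.

Order $S$ so that the first degree is prime to $p$. Then the corner entry of $\tilde Y$ is a unit
of $\Lambda$, and we can clear the rest of the first row and column. This translates the remaining
block by a matrix over $I$ which is independent of that block. So $I^r/I^r\tilde Y$ has the law of
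$I^{r-1}/I^{r-1}Y$.

Finally, suppose $p^e$ kills $T$, and let $D$ be a finitely generated $\Lambda$-module of
$\Z_p$-rank at least one. The group $D/p^{2e+1}D$ shows whether $D$ has rank one and torsion killed
by $p^e$. If it has, the torsion is isomorphic to the image of $(D/p^{2e}D)[p^e]$ in $D/p^eD$. So
both events in the corollary are given by the same property of $\cG_{\leqslant c}$ for large $c$,
and Theorem \ref{T0.1} applies.
\end{proof}

\end{document}
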